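\documentclass[12pt]{article}
\usepackage{amsmath,amsthm,amssymb}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}{Lemma}[section]
\newtheorem{cor}{Corollary}[section]
\newtheorem{remark}{Remark}[section]
\newtheorem{proposition}{Proposition}[section]
\numberwithin{equation}{section}

\newcommand{\D}{{\rm d}}
\newcommand{\dx}{\,\D x}
\newcommand{\rz}{\mathbb{R}}
\newcommand{\eps}{\varepsilon}
\newcommand{\loc}{{\rm loc}}
\newcommand{\bv}{\operatorname{BV}}
\newcommand{\dv}{\operatorname{div}}
\newcommand{\osc}{\operatorname*{osc}}
\newcommand{\ind}{\mathbf{1}}

\title{Variational problems in the plane\\ without growth conditions}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\parindent0em
\parskip1ex
\maketitle

\begin{abstract}
We study scalar local minimizers of
\[
J[w]=\int_\Omega f(\nabla w)\dx ,\qquad \Omega\subset\rz^2 ,
\]
and of its relaxation, for a convex density $f$ of at least linear growth. We show that
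$Df(\nabla u)\cdot\nabla u-f(\nabla u)$ satisfies an interior estimate with an absolute constant. No upper growth
bound, ellipticity ratio or splitting structure is involved. It follows that all local minimizers are locally
Lipschitz if $f$ has no asymptote along any ray. This covers every convex density of superlinear growth.
For densities of splitting-type the condition is also necessary, so that $\mu=2$ is the exact threshold for the
local regularity of problems with linear or mixed linear-superlinear growth. For an arbitrary strictly convex
density, either all local minimizers are locally Lipschitz or there is one which jumps across a segment.
In particular we obtain $C^{1,\alpha}$-regularity for planar $\mu$-elliptic problems in the limit case
$\mu=3$.\footnote{AMS-Classification: 49N60, 49J45, 35J62, 35B45}
\end{abstract}

\section{Introduction}\label{intro}

The theory of nonstandard growth asks which properties of a convex density $f$ force the local minimizers of
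\begin{equation}\label{J}
J[w]=\int_\Omega f(\nabla w)\dx
\end{equation}
to have a locally bounded gradient. If $f$ is smooth with $D^2f>0$, this is the only obstacle to
full regularity. We begin with the results which are closest to our subject.

The unbounded minimizers found by Giaquinta \cite{Gi} and Marcellini \cite{Ma} show that some restriction on $f$
is needed in higher dimensions. The usual one is
\begin{equation}\label{pq}
c_1(1+|\xi|)^{p-2}|\eta|^2\le D^2f(\xi)(\eta,\eta)\le c_2(1+|\xi|)^{q-2}|\eta|^2
\end{equation}
together with a bound for $q/p$. Such bounds also occur in the results for the plane, where
Sch\"affner \cite{Sc} improved the classical range $q<2p$ to $q<3p$. For general growth the upper and
the lower eigenvalue of $D^2f$ are coupled in a similar way, see \cite{EPT} and the references given there.
The gap condition can be dropped for special densities, for instance for bounded minimizers of
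$\sum_i|\xi_i|^{p_i}$ with $p_i\ge2$ (Bousquet and Brasco \cite{BB}).

For densities of linear growth the counterpart of \eqref{pq} is $\mu$-ellipticity,
\begin{equation}\label{mu}
c_1(1+|\xi|)^{-\mu}|\eta|^2\le D^2f(\xi)(\eta,\eta)\le c_2(1+|\xi|)^{-1}|\eta|^2 .
\end{equation}
Bounded generalized minimizers are of class $C^{1,\alpha}$ if $\mu<3$ (see \cite{Bi}) and of class $W^{1,1}$ if
$\mu=3$ (Beck and Schmidt \cite{BS}). The planar case $\mu=3$ is discussed in Section~5 of \cite{BF3}, where
$C^1$-regularity is not obtained. We refer to \cite{BGS} and \cite{Gm} for recent work on Sobolev regularity, and to
\cite{DF} for minimizers whose gradient blows up along a line.

Our starting point is the paper \cite{BF2} of Bildhauer and Fuchs, which continues \cite{BF1}. It treats
\begin{equation}\label{split}
f(\xi)=f_1(\xi_1)+f_2(\xi_2)
\end{equation}
with $f_1$ of linear growth, $f_1''(t)\ge c(1+|t|)^{-\mu}$, and with $f_2$ of superlinear growth. Under further bounds for
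$f_1''$ and $f_2''$ they prove higher integrability of $\partial_2u$. If in addition $\mu<2$, they obtain regularity
and uniqueness.

We show that for scalar problems in the plane neither the splitting structure nor any relation
between upper and lower bounds is needed. The only source of singularities is an asymptote of $f$.

Let us fix the framework. Throughout, $\Omega\subset\rz^2$ is a domain and $f:\rz^2\to\rz$ is convex.
When we speak of minimizers we assume that
\begin{equation}\label{coerc}
f(\xi)\ge a_1|\xi|-a_2\qquad\mbox{with some } a_1>0,\ a_2\ge0 .
\end{equation}
Let $f^\infty(\xi)=\lim_{t\to\infty}f(t\xi)/t\in[0,\infty]$. For $w\in\bv_\loc(\Omega)$ with
$Dw=\nabla^aw\dx+D^sw$ we consider the measure
\[
f(Dw)=f(\nabla^aw)\dx+f^\infty\Big(\frac{\D D^sw}{\D|D^sw|}\Big)\,|D^sw| .
\]
We call $u\in\bv_\loc(\Omega)$ a \emph{local minimizer} if $f(Du)$ is locally finite and
\[
f(Du)(\Omega')\le f(Dw)(\Omega')
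\]
for all open $\Omega'\Subset\Omega$ and all $w\in\bv_\loc(\Omega)$ such that $w-u$ has compact support in
$\Omega'$. For superlinear $f$ these are the usual local minimizers of \eqref{J} in $W^{1,1}_\loc(\Omega)$.
The solutions of the relaxed Dirichlet problems in \cite{BF1} and \cite{BF2} are local minimizers as well.

Let $\nu\in S^1$. We say that $f$ has an \emph{asymptote in direction $\nu$} if $f^\infty(\nu)<\infty$ and
$f(t\nu)-tf^\infty(\nu)$ has a finite limit as $t\to\infty$. For $f\in C^2$ the absence of asymptotes means
\begin{equation}\label{noas}
\int_0^\infty t\,D^2f(t\nu)(\nu,\nu)\,\D t=\infty\qquad\mbox{for every }\nu\in S^1 .
\end{equation}
Conditions of this kind are known from one-dimensional problems (Cellina \cite{Ce}) and from the boundary
behaviour for radial densities (Beck, Bul\'{\i}\v{c}ek and Maringov\'a \cite{BBM}).

After some preparations in Section \ref{prelim} we prove the main estimate in Section \ref{apriori}.
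It states that solutions of the Euler equation in a disc $B_R(x_0)$ satisfy
\begin{equation}\label{main}
Df(\nabla u)\cdot\nabla u-f(\nabla u)+f(0)\le
\max_{|\xi|\le c_0R^{-1}\osc u}\big[f(\xi)+f(-\xi)-2f(0)\big]
\end{equation}
at the point $x_0$, where $c_0$ is an absolute constant (Theorem \ref{thm main}).
Since $c_0$ does not depend on $f$, the approximation procedure of Section \ref{approx} makes this estimate
available for all convex densities.

In Section \ref{reg} we conclude that the stress is always locally bounded, and that
\emph{every local minimizer is locally Lipschitz if $f$ has no asymptote} (Theorem \ref{thm reg}).
This includes \eqref{pq} for all $1<p\le q<\infty$, and indeed every convex density of superlinear growth.
In the case \eqref{split} it gives $\partial_2u\in L^\infty_\loc$ without any ellipticity, and a
locally bounded gradient for $\mu\le2$.

Section \ref{sing} deals with densities which have an asymptote. In the splitting case there is then a
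bounded local minimizer with a jump, so that our condition is necessary and sufficient (Corollary \ref{cor split}).
In general an asymptote need not produce singularities, as the area integrand shows. However, for strictly
convex $f$ we prove that a jump can be inserted next to any singular point (Theorem \ref{thm seg}). Thus
$W^{1,1}$-regularity of all bounded local minimizers already implies Lipschitz regularity. This settles
the planar scalar case $\mu=3$ of \eqref{mu}.

The tools come from the classical theory of minimal surfaces. Counting sign changes on the boundary goes back to
Rad\'o \cite{Ra}. The use of this count for a comparison with a special solution having the same tangent plane is
due to Finn \cite{Fi} and to Finn and Osserman \cite{FO}, who worked with Scherk's surface. Conjugate functions and
straight lines of divergence appear in the work of Jenkins and Serrin \cite{JS}. For general $f$ no explicit
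solutions are known. We use instead the solutions whose boundary values approximate a step function. They are
monotone in one direction, and this gives a sign in the conservation law associated with translations in that direction.

\section{Preliminaries}\label{prelim}

We write $B_r=B_r(0)$, $a^\perp=(-a_2,a_1)$ and $\det(a,b)=a_1b_2-a_2b_1$, so that $\det(a,b^\perp)=a\cdot b$.
A \emph{smooth density} is a function $f\in C^\infty(\rz^2)$ with $D^2f>0$ everywhere.
In this section and in the next one $f$ is a smooth density, and a \emph{solution} is a $C^\infty$-function with
\begin{equation}\label{euler}
\dv Df(\nabla u)=0 .
\end{equation}
We use two classical facts.

(a) For a disc $B$ and $g\in C^\infty(\overline B)$ there is a unique solution $w\in C^\infty(\overline B)$ with
$w=g$ on $\partial B$. It minimizes $J$ for these boundary values, and $\|w\|_{C^2(\overline B)}$ is
bounded in terms of $f$, $B$ and $\|g\|_{C^3(\overline B)}$. No growth condition is needed here, because $g$
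satisfies the bounded slope condition, see \cite{GT}, Sections 11.3 and 12.4.

(b) The difference $U$ of two solutions solves a linear elliptic equation $\dv(A\nabla U)=0$ with smooth coefficients.
Hence it satisfies the maximum principle. If $U\not\equiv0$, $U(y)=0$ and $\nabla U(y)=0$, then by the theorem
of Hartman and Wintner \cite{HW} we have $U(x)=h(x-y)+o(|x-y|^m)$. Here $h\ne0$ is a homogeneous polynomial
of degree $m\ge2$ which is harmonic after a linear change of variables.

The first lemma is Rad\'o's.

\begin{lemma}\label{rado}
Let $Q$ be a bounded convex domain and let $U\in C^\infty(\overline Q)$, $U\not\equiv0$, be the difference of two solutions.
Suppose that $U(y)=0$ and $\nabla U(y)=0$ at some $y\in Q$. Then $y$ belongs to the closures of two different
components of $\{x\in Q: U>0\}$. Moreover, there are four points in cyclic order on $\partial Q$ at which $U$ is
alternately positive and negative.
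\end{lemma}

\emph{Proof.} By (b) there are four short segments starting from $y$ on which, in cyclic order, $U$ has the
signs $+,-,+,-$. By the maximum principle the closure of each component of $\{U\ne0\}$ contains a point of $\partial Q$
at which $U\ne0$.

Suppose that the two positive segments belong to the same component. Then there is a Jordan curve in
$\{U>0\}\cup\{y\}$ which encloses one of the negative segments together with its component. This is impossible.
The same holds with the signs exchanged. Hence the segments lie in four different components, and inside these components
they can be continued to arcs ending on $\partial Q$ at points where $U\neq0$. The arcs meet only at $y$, so their
endpoints have the same cyclic order as the segments. \qed

The second lemma combines this information with a conjugate function.

\begin{lemma}\label{para}
Let $Q$ be an open parallelogram, $w\in C^\infty(\overline Q)$ a solution, $y\in Q$ and
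\[
U(x)=w(x)-w(y)-\nabla w(y)\cdot(x-y).
\]
Suppose that $U>0$ on one closed side of $Q$ and $U<0$ on the opposite one. Let $V\in C^\infty(\overline Q)$ satisfy
$V(y)=0$ and
\[
\det(\nabla U,\nabla V)>0\qquad\mbox{wherever }\nabla U\ne0 .
\]
Then $V$ has a zero on one of the two remaining closed sides.
\end{lemma}

\emph{Proof.} Otherwise $|V|>\delta>0$ on these two sides. All points of $Q$ near the side on which $U>0$ belong to one
component of $\{U>0\}$. By Lemma \ref{rado} there is another component $G$ with $y\in\overline G$, and $\overline G$ meets
neither of the first two sides. The function $U\ind_G$ is Lipschitz in $Q$.

Choose $\varphi\in C_0^\infty(-\delta,\delta)$ with $\varphi\ge0$ and $\varphi(0)>0$. Then $\zeta=\varphi(V)\,U\ind_G$ has compact
support in $Q$, and therefore
\[
0=\int_Q\det(\nabla\zeta,\nabla V)\dx=\int_G\varphi(V)\det(\nabla U,\nabla V)\dx .
\]
It follows that $\nabla(U\ind_G)=0$ a.e.~in a disc around $y$. Hence $U\ind_G=0$ in this disc, which contradicts
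$y\in\overline G$. \qed

\section{Apriori estimate}\label{apriori}

For a smooth density we let
\begin{equation}\label{defP}
P_f(\xi)=Df(\xi)\cdot\xi-f(\xi)+f(0)=\int_0^1t\,D^2f(t\xi)(\xi,\xi)\,\D t .
\end{equation}
The function $P_f$ vanishes at $0$ and is strictly increasing along rays. In terms of the conjugate function we have
$P_f(\xi)=f^*(Df(\xi))+f(0)$. We also let
\[
\omega_f(r)=\max_{|\xi|\le r}\big[f(\xi)+f(-\xi)-2f(0)\big] .
\]
By convexity $c\,\omega_f(r)\le\omega_f(cr)$ for $c\ge1$. Adding an affine function to $f$ changes neither $P_f$, nor
$\omega_f$, nor the equation \eqref{euler}.

\begin{theorem}\label{thm main}
There is an absolute constant $c_0$ with the following property. If $f$ is a smooth density and $u$ is a
bounded solution in $B_R(x_0)$, then
\[
P_f\big(\nabla u(x_0)\big)\le\omega_f\Big(\frac{c_0}{R}\osc_{B_R(x_0)}u\Big).
\]
\end{theorem}

\emph{Proof of Theorem \ref{thm main}.} We first prove the estimate for a family of special solutions, and then
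we show that these are extremal.

\emph{Step 1. Comparison solutions.} Fix an odd nondecreasing function $\Theta\in C^\infty(\rz)$ which is concave on
$[0,\infty)$ and satisfies
\[
\Theta(t)=2t\quad\mbox{for }|t|\le\tfrac14,\qquad\Theta(t)=1\quad\mbox{for }t\ge1 .
\]
For $\nu\in S^1$ and $0<\eps\le1/2$ let $w_{\nu,\eps}\in C^\infty(\overline B_1)$ be the solution with
\begin{equation}\label{data}
w_{\nu,\eps}(x)=\Theta\Big(\frac{x\cdot\nu}{\eps}\Big)\qquad\mbox{on }\partial B_1 .
\end{equation}
In Steps 1 and 2 we write $w=w_{\nu,\eps}$ and rotate the coordinates so that $\nu=e_1$.

\begin{proposition}\label{prop mono}
The function $w$ is odd, $|w|\le1$, and $\partial_1w>0$ in $B_1$. Moreover,
\begin{equation}\label{cone}
|\partial_2w|\le8(1+\partial_1w)\quad\mbox{and}\quad|\nabla w|\le9(1+\partial_1w)\qquad\mbox{in }B_{1/2}.
\end{equation}
\end{proposition}

\emph{Proof of Proposition \ref{prop mono}.} The function $-w(-x)$ is a solution with the same boundary values, so
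$w$ is odd. The bound $|w|\le1$ follows from the maximum principle.

Let $y\in B_1$, $p=\nabla w(y)$, $\ell(x)=w(y)+p\cdot(x-y)$ and $U=w-\ell$. The boundary values \eqref{data} are not
affine, so Lemma \ref{rado} provides four points of $\partial B_1$ with alternating signs of $U$.

Suppose that $p_1\le0$. Then $h(t)=\Theta(t/\eps)-p_1t$ is odd, and it is positive, nondecreasing and concave on $(0,\infty)$.
Hence $x\mapsto(h(x_1),x_2)$ maps $\partial B_1$ homeomorphically onto the boundary of the convex set
\[
\Big\{(z,x_2):\ |x_2|\le1,\ |z|\le h\Big(\sqrt{1-x_2^2}\Big)\Big\}.
\]
On $\partial B_1$ we have $U=h(x_1)-p_2x_2+{\rm const}$, which is an affine function of the image point. An affine function
cannot have alternating signs at four points in cyclic order on a convex curve, since the two diagonals intersect.
This proves $p_1>0$.

Now let $|y|<1/2$ and suppose that $p_2>8(1+p_1)$. On the two arcs of $\partial B_1$ where $\pm x_2\ge3/4$ we have
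\[
\pm\ell\ge\tfrac14p_2-2p_1-1>1 ,
\]
so $U$ has no zero there. On each of the two remaining arcs $|x_1|>1/2\ge\eps$. There $w$ is constant, and the derivative of $\ell$
along the arc with respect to $x_2$ is $p_2-p_1x_2/x_1\ge p_2-2p_1>0$. Thus $U$ has at most two zeros on $\partial B_1$, a
contradiction. The case $p_2<-8(1+p_1)$ is excluded in the same way. \qed

\emph{Step 2. The estimate for the comparison solutions.}

\begin{proposition}\label{prop est}
There is an absolute constant $c_1$ such that for all $\nu$ and $\eps$
\[
P_f\big(\nabla w_{\nu,\eps}(0)\big)\le\omega_f(c_1).
\]
\end{proposition}

\emph{Proof of Proposition \ref{prop est}.} Let $\Lambda=2000$. After subtracting an affine function and multiplying by a
positive constant we may assume that
\[
f(0)=0,\qquad Df(0)=0,\qquad\omega_f(\Lambda)=1 .
\]
Then $f\ge0$, and $f(\xi)\le1$ for $|\xi|\le\Lambda$. We let
\[
\sigma=Df(\nabla w),\qquad P=P_f(\nabla w)=\sigma\cdot\nabla w-f(\nabla w).
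\]
It is enough to show that $P(0)\le4000$, for then the claim holds with $c_1=4000\Lambda$.
Since $P=\sup_\xi[\sigma\cdot\xi-f(\xi)]$, we have
\begin{equation}\label{sigma}
|\sigma|\le\frac{1+P}{\Lambda}.
\end{equation}
Consider the vector field
\[
T=\partial_1w\,\sigma-f(\nabla w)\,e_1=\big(P-\sigma_2\partial_2w,\ \sigma_2\partial_1w\big).
\]
From $\dv\sigma=0$ and the definition of $P$ we get
\begin{equation}\label{T}
\dv T=0,\qquad T\cdot\nabla w=P\,\partial_1w>0,\qquad|T|\le P+|\sigma||\nabla w| .
\end{equation}

We first bound $T$ in $L^1$. Let
\[
\psi(x)=2-12\big(|x|-\tfrac14\big)_+,\qquad E=\{w+\psi>0\}.
\]
Then $B_{1/4}\subset E\subset B_{1/2}$, and in particular $|E|\le1$. Testing $\dv\sigma=0$ and $\dv T=0$ with
$(w+\psi)_+$ gives
\[
\int_EP\dx\le\int_E\sigma\cdot\nabla w\dx\le12\int_E|\sigma|\dx,\qquad
\int_EP\,\partial_1w\dx\le12\int_E|T|\dx .
\]
The first estimate and \eqref{sigma} yield $\int_EP\dx\le1$. As $w$ is increasing in $x_1$ and $|w|\le1$, we also have
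$\int_E\partial_1w\dx\le2$. Now \eqref{T}, \eqref{sigma} and \eqref{cone} imply
\[
\int_E|T|\dx\le1+\frac9\Lambda\int_E(1+P)(1+\partial_1w)\dx\le1+\frac9\Lambda\Big(4+12\int_E|T|\dx\Big),
\]
and hence $\int_{B_{1/4}}|T|\dx\le2$.

Next define $Y$ on $B_1$ by $Y(0)=0$ and
\[
\nabla Y=T^\perp=P\,e_2-\sigma_2\nabla w .
\]
There is a radius $r\in(1/8,1/4)$ with $\int_{\partial B_r}|\nabla Y|\,\D\mathcal H^1\le16$. By \eqref{T} the function $Y$ has no
critical points, so its extrema over $\overline B_r$ are attained on $\partial B_r$. Therefore
\begin{equation}\label{Y}
|Y|\le16\qquad\mbox{in }B_{1/8}.
\end{equation}

We now turn to the pointwise bound. Let $p=\nabla w(0)$, $s=\sigma(0)$ and $P_0=P(0)$. If $|p|\le\Lambda/2$, then by convexity
$P_0\le f(2p)-2f(p)\le1$. Otherwise \eqref{cone} gives $p_1\ge100$ and $|p_2|\le9p_1$. In this case the closure of the
parallelogram
\[
Q=\Big\{x:\ |p\cdot x|<2,\ |x_2|<\frac1{200}\Big\}
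\]
is contained in $B_{1/8}$. Recall that $w(0)=0$ and let
\[
U=w-p\cdot x,\qquad V=Y+s_2w-P_0x_2 .
\]
The function $U$ has opposite signs on the two sides $p\cdot x=\pm2$. Moreover $V(0)=0$ and
$\nabla V=(P-P_0)e_2-(\sigma_2-s_2)\nabla w$. Writing $q=\nabla w$ we compute
\begin{align*}
\det(\nabla U,\nabla V)&=(P-P_0)(q_1-p_1)+(\sigma_2-s_2)(p_1q_2-p_2q_1)\\
&=q_1\big[P-P_0-(\sigma-s)\cdot p\big]+p_1\big[P_0-P+(\sigma-s)\cdot q\big]\\
&=q_1\big[f(p)-f(q)-\sigma\cdot(p-q)\big]+p_1\big[f(q)-f(p)-s\cdot(q-p)\big].
\end{align*}
Here $\sigma=Df(q)$, $s=Df(p)$ and $p_1,q_1>0$. So the last expression is positive wherever $q\ne p$. By Lemma \ref{para} the
function $V$ vanishes at a point of $\overline Q$ with $|x_2|=1/200$. At this point \eqref{Y} and \eqref{sigma} give
\[
\frac{P_0}{200}\le16+|s|\le16+\frac{1+P_0}{2000},
\]
hence $P_0\le4000$. \qed

\emph{Step 3. Matching the tangent planes.} Let $u$ be as in the theorem. We may suppose that
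$m=\osc_{B_R(x_0)}u>0$. The function $[u(x_0+Rx/3)-u(x_0)]/(4m)$ is a solution for the density $\xi\mapsto f(12m\xi/R)$.
Hence the theorem follows with $c_0=12c_1$ once we know that
\begin{equation}\label{red}
P_f\big(\nabla u(0)\big)\le\omega_f(c_1)
\end{equation}
for every smooth density and every solution $u$ in $B_3$ with $u(0)=0$ and $|u|\le1/4$.

Suppose that \eqref{red} fails, and let $p=\nabla u(0)$. Note that $p\ne0$. Fix $\eps\le1/2$ with
\begin{equation}\label{eps}
\frac1\eps>\max_{\overline B_2}|\nabla u|
\end{equation}
and write $w_\nu=w_{\nu,\eps}$. We claim that there are $\nu\in S^1$ and $y\in B_1$ such that
\begin{equation}\label{match}
w_\nu(y)=0,\qquad\nabla w_\nu(y)=p .
\end{equation}

By the bound and the uniqueness in (a), the map $\nu\mapsto w_\nu\in C^1(\overline B_1)$ is continuous. For $t\in[0,1]$
consider the chord $\{x\in\overline B_1:x\cdot\nu^\perp=t\}$. By Proposition \ref{prop mono} and \eqref{data} it
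contains exactly one zero $y(\nu,t)$ of $w_\nu$, and this zero lies in $B_1$ if $t<1$. Being unique, it depends continuously on
$(\nu,t)$. Moreover $y(\nu,0)=0$ and $y(\nu,1)=\nu^\perp$. Define the continuous map
\[
H:S^1\times[0,1]\to\rz^2,\qquad H(\nu,t)=\nabla w_\nu\big(y(\nu,t)\big)-p .
\]
The vector $\nu$ is tangent to $\partial B_1$ at $\nu^\perp$. Thus $H(\nu,1)\cdot\nu=2/\eps-p\cdot\nu>0$, and the loop
$H(\cdot,1)$ has winding number $1$ about the origin.

On the other hand, $H(\cdot,0)$ omits the ray $\{\lambda p:\lambda\ge0\}$. Indeed, $\nabla w_\nu(0)=(1+\lambda)p$ would imply
\[
P_f\big(\nabla w_\nu(0)\big)\ge P_f(p)>\omega_f(c_1),
\]
contrary to Proposition \ref{prop est}. So $H(\cdot,0)$ has winding number $0$. Therefore $H$ has a zero with $0<t<1$,
and this is \eqref{match}.

\emph{Step 4. Conclusion.} With $\nu$ and $y$ from \eqref{match} let
\[
U(x)=w_\nu(x)-u(x-y),\qquad x\in\overline B_1 .
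\]
Then $U(y)=0$ and $\nabla U(y)=0$. At the points of $\partial B_1$ with $|x\cdot\nu|\ge\eps/4$ we have $|w_\nu|\ge1/2$, hence
$U\ne0$. On each of the two arcs $|x\cdot\nu|\le\eps/4$ the tangential derivative of $w_\nu$ has modulus at least $1/\eps$. By
\eqref{eps} the function $U$ is strictly monotone on these arcs. Thus $U$ has at most two zeros on $\partial B_1$. This
contradicts Lemma \ref{rado} and proves Theorem \ref{thm main}. \qed

\begin{remark}
For the model density $|\xi|^p$ the inequality \eqref{main} reads $|\nabla u(x_0)|\le c\,(p-1)^{-1/p}R^{-1}\osc u$ with an
absolute constant $c$. If a smooth density has linear growth and $D^2f(\xi)(\xi,\xi)\ge c>0$ for $|\xi|\ge1$, then
$P_f(\xi)\ge c\log|\xi|$ and we obtain $|\nabla u(x_0)|\le\exp(CR^{-1}\osc u)$.
\end{remark}

\section{Approximation procedure}\label{approx}

From now on $f$ is only convex and satisfies \eqref{coerc}. Adding a constant we may suppose that $f\ge0$.
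Let $\varrho_\delta$ be a radially symmetric mollifier of radius $\delta$. We define
\begin{equation}\label{fk}
f_k(\xi)=(f*\varrho_{\delta_k})(\xi)+\delta_k\Big(\sqrt{1+|\xi|^2}-\xi_1\Big),
\end{equation}
where $\delta_k>0$ is so small that $f_k\le f+1/k$ on $\{|\xi|\le k^3\}$. Each $f_k$ is a smooth density, and
$f_k\ge f$ on $\rz^2$.

Let $0\le\eta\in C_0^\infty(\Omega)$. If locally Lipschitz functions $v_k$ converge in $L^1_\loc$ to $v\in\bv_\loc$,
then by lower semicontinuity (\cite{AFP}, Theorem 2.34)
\begin{equation}\label{lsc}
\int\eta\,f(Dv)\le\liminf_{k\to\infty}\int\eta\,f(\nabla v_k)\dx\le\liminf_{k\to\infty}\int\eta\,f_k(\nabla v_k)\dx .
\end{equation}
For $z\in\bv_\loc$ and $z_k=z*\varrho_{1/k}$, Jensen's inequality gives $f(\nabla z_k)\le f(Dz)*\varrho_{1/k}$. Since
$|\nabla z_k|\le Ck^2$ on the support of $\eta$, it follows that
\begin{equation}\label{jensen}
\limsup_{k\to\infty}\int\eta\,f_k(\nabla z_k)\dx\le\int\eta\,f(Dz).
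\end{equation}

Suppose now that $B$ is a disc and that the functions $w_k\in C^\infty(\overline B)$ satisfy
\begin{equation}\label{wk}
\dv Df_k(\nabla w_k)=0,\qquad|w_k|\le M\qquad\mbox{in }B .
\end{equation}
We always write $\sigma_k=Df_k(\nabla w_k)$. Note that $|\sigma_k|\le f_k^*(\sigma_k)+\max_{|\xi|\le1}f_k(\xi)$.
By Theorem \ref{thm main}, on each compact subset of $B$ we have
\begin{equation}\label{N}
f_k^*(\sigma_k)\le P_{f_k}(\nabla w_k)\le N,\qquad|\sigma_k|\le N
\end{equation}
with a constant $N$ independent of $k$. Passing to a subsequence, $\sigma_k$ converges weakly$^*$ in $L^\infty_\loc(B)$ to a
field $\sigma$ with $\dv\sigma=0$. Finally we introduce the functions
\begin{align*}
\gamma_k(x,\xi)&=f_k(\xi)+f_k^*(\sigma_k(x))-\sigma_k(x)\cdot\xi\\
&=f_k(\xi)-f_k(\nabla w_k(x))-\sigma_k(x)\cdot\big(\xi-\nabla w_k(x)\big),
\end{align*}
which are nonnegative and convex in $\xi$.

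\begin{lemma}\label{lem approx}
Let $u$ be a local minimizer, $u_k=u*\varrho_{1/k}$ and $B_R(x_0)\Subset\Omega$. Then there are a disc $B=B_r(x_0)$
with $R/2<r<R$ and a number $M$ such that, for a subsequence, there exist functions $w_k$ satisfying \eqref{wk},
$w_k=u_k$ on $\partial B$ and
\[
\int_B\gamma_k(x,\nabla u_k)\dx\to0 .
\]
\end{lemma}

\emph{Proof.} By Fatou's lemma there are $r\in(R/2,R)$ and a subsequence for which
$\int_{\partial B}(|u_k|+|\nabla u_k|)\,\D\mathcal H^1$ is bounded. Hence $|u_k|\le M$ on the circle $\partial B$. Let $w_k$ be the
solution for $f_k$ in $B$ with boundary values $u_k$, extended by $u_k$ outside of $B$. Then \eqref{wk} holds.

By \eqref{jensen} and the minimality of $w_k$ the energies of the $w_k$ in $B$ are bounded. On account of \eqref{coerc} we may assume that $w_k\to w$
in $L^1_\loc$, where $w\in\bv_\loc(\Omega)$ and $w=u$ outside of $B$. Let $0\le\eta\in C_0^\infty(\Omega)$ with $\eta=1$ on
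$B_R(x_0)$. Since $\int_B\sigma_k\cdot\nabla(u_k-w_k)\dx=0$, we have
\[
\int_B\gamma_k(x,\nabla u_k)\dx=\int\eta\,f_k(\nabla u_k)\dx-\int\eta\,f_k(\nabla w_k)\dx .
\]
By \eqref{jensen} and \eqref{lsc} the upper limit of the right-hand side is at most $\int\eta\,f(Du)-\int\eta\,f(Dw)$.
This is nonpositive because $u$ is a local minimizer. \qed

The bound \eqref{N} allows us to use $\sigma$ as a calibration.

\begin{lemma}\label{lem cal}
Assume \eqref{wk}. Let $v_k\in C^\infty(B)$ converge in $L^1(B)$ to $v\in\bv(B)$, and suppose that
$\int_B\gamma_k(x,\nabla v_k)\dx\to0$. Then for all $z\in\bv_\loc(B)$ and $0\le\eta\in C_0^\infty(B)$
\begin{equation}\label{cal}
\int\eta\,f(Dz)\ge\int\eta\,f(Dv)-\int(z-v)\,\sigma\cdot\nabla\eta\dx .
\end{equation}
\end{lemma}

\emph{Proof.} For $z_k=z*\varrho_{1/k}$ we have
\[
f_k(\nabla z_k)\ge\sigma_k\cdot\nabla z_k-f_k^*(\sigma_k)=f_k(\nabla v_k)-\gamma_k(x,\nabla v_k)+\sigma_k\cdot\nabla(z_k-v_k).
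\]
We multiply by $\eta$ and integrate the last term by parts, using $\dv\sigma_k=0$. The claim follows from
\eqref{jensen}, \eqref{lsc} and the weak$^*$ convergence of $\sigma_k$. \qed

Clearly $z$ only needs to be defined in a neighbourhood of the support of $\eta$.

\section{Regularity and uniqueness of solutions}\label{reg}

We first express the absence of asymptotes in a form which is stable under approximation. Let
\[
d_f(\xi)=f(\xi)-2f(\xi/2)+f(0).
\]
By convexity $d_f$ is nonnegative and nondecreasing along rays, and $d_f\le P_f$ if $f$ is smooth.

\begin{lemma}\label{lem as}
The density $f$ has an asymptote in direction $\nu$ if and only if $d_f(t\nu)$ is bounded for $t>0$. It has no asymptote in any
direction if and only if $d_f(\xi)\to\infty$ as $|\xi|\to\infty$.
\end{lemma}

\emph{Proof.} An asymptote obviously makes $d_f(t\nu)$ bounded. Conversely let $d_f(t\nu)\le C$ and
$m(t)=(f(t\nu)-f(0))/t$. Then $m(2t)-m(t)\le C/(2t)$, and summation gives $f^\infty(\nu)-m(t)\le C/t$. Hence the nonincreasing
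function $f(t\nu)-tf^\infty(\nu)$ is bounded from below. The second statement follows from the first by the monotonicity
of $d_f$ along rays and the compactness of $S^1$. \qed

\begin{theorem}\label{thm reg}
Let $f$ be convex with \eqref{coerc}, and let $u$ be a local minimizer.
\begin{enumerate}
\item[i)] Near each point of $\Omega$ there is a bounded field $\sigma$ with $\dv\sigma=0$ and $\sigma\in\partial f(\nabla^au)$ a.e.
\item[ii)] If $f$ has no asymptote, in particular if $f(\xi)/|\xi|\to\infty$ as $|\xi|\to\infty$, then $u$ is locally Lipschitz in $\Omega$.
\end{enumerate}
\end{theorem}

\emph{Proof of Theorem \ref{thm reg}.} We use the notation of Lemma \ref{lem approx}. Apply \eqref{cal} with $v_k=u_k$ and
$z=u+\xi\cdot x$. As $\dv\sigma=0$ and $\eta$ is arbitrary, we obtain
\begin{equation}\label{subdiff}
f(\nabla^au+\xi)\ge f(\nabla^au)+\sigma\cdot\xi\qquad\mbox{a.e.~in $B$, for all }\xi\in\rz^2 .
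\end{equation}
This proves i).

For ii) let $N$ be the constant in \eqref{N} for $\overline B_{R/4}(x_0)$. By Lemma \ref{lem as} there is $L>0$ such that
$d_f\ge N+2$ on $\{|\xi|=L\}$. Then $P_{f_k}\ge d_{f_k}\ge N+1$ on this circle for large $k$.

Fix $x\in B_{R/4}(x_0)$ and $\xi$ with $|\xi|=L$. The convex function $h(t)=\gamma_k(x,t\xi)\ge0$ satisfies
\[
h'(1)-h(1)=P_{f_k}(\xi)-P_{f_k}(\nabla w_k(x))\ge1 .
\]
Hence $h(t)\ge t-1$ for $t\ge1$. We conclude that
\[
\int_{B_{R/4}(x_0)}\big(|\nabla u_k|-L\big)_+\dx\le L\int_B\gamma_k(x,\nabla u_k)\dx\to0 .
\]
Thus $u$ is Lipschitz with constant $L$ in $B_{R/4}(x_0)$. \qed

\begin{cor}\label{cor reg}
Suppose that $f$ satisfies \eqref{coerc} and has no asymptote.
\begin{enumerate}
\item[i)] If $f\in C^2$ and $D^2f>0$, then every local minimizer is of class $C^{1,\alpha}(\Omega)$ for all $\alpha<1$. If in addition
$f$ is smooth or analytic, then so is every local minimizer.
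\item[ii)] If $f$ is strictly convex, then any two solutions of finite energy of the same relaxed Dirichlet problem on a bounded
Lipschitz domain differ by a constant.
\end{enumerate}
\end{cor}

\emph{Proof.} Along a Lipschitz minimizer the Euler equation is uniformly elliptic, so i) follows from the classical theory
(see \cite{GT}). In ii) the relaxed functional is convex, and by strict convexity of $f$ the two solutions have the same $\nabla^a$.
Both are local minimizers, so by Theorem \ref{thm reg} their derivatives have no singular part. \qed

\begin{remark}\label{rem split}
Let $f$ be as in \eqref{split}, with $f_1$ of linear and $f_2$ of superlinear growth. Then $\partial_2u$ has no singular part, and
$\sigma_2\in\partial f_2(\partial_2u)$. So Theorem \ref{thm reg}, i), gives $\partial_2u\in L^\infty_\loc(\Omega)$ for every local
minimizer, without any assumption on $f_1''$ or $f_2''$.
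\end{remark}

\section{Singular solutions}\label{sing}

\subsection{Asymptotes with a non-affine profile}

Suppose that $f$ has an asymptote in direction $\nu$. For each $s\in\rz$ the function $t\mapsto f(t\nu+s\nu^\perp)-tf^\infty(\nu)$ is
nonincreasing. We call its limit
\[
g_\nu(s)=\lim_{t\to\infty}\big[f(t\nu+s\nu^\perp)-tf^\infty(\nu)\big]
\]
the \emph{profile} of the asymptote. The function $g_\nu:\rz\to[-\infty,\infty)$ is convex and finite at $0$, hence it is finite everywhere.

\begin{theorem}\label{thm jump}
Let $f$ be convex with \eqref{coerc}. Suppose that $f$ has an asymptote in direction $\nu$ whose profile is not affine.
Then there is a bounded local minimizer $u$ in $B_1$ such that $u\ge1$ on $\{x\cdot\nu>0\}$ and $u\le-1$ on $\{x\cdot\nu<0\}$.
\end{theorem}

\emph{Proof of Theorem \ref{thm jump}.} We may take $\nu=e_1$. Since the profile has two different slopes, there are $a>0$ and an affine
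function $l$ with $\partial_1l=f^\infty(e_1)$ such that $\hat f=f-l$ is nonincreasing in $\xi_1$ and $\hat f(\xi)\ge a|\xi_2|$. By
\eqref{fk} the functions $\hat f_k=f_k-l$ have the same two properties, and $\hat f_k(0)\le\hat f(0)+1$. We let
\[
M=1+\frac2a\big(\hat f(0)+1\big).
\]
For $k\ge2$ let $w_k$ be the solution for $f_k$ in $B_1$ with boundary values $M\Theta(kx_1)$. Proposition \ref{prop mono},
applied to the density $f_k(M\,\cdot)$, shows that $w_k$ is odd, $|w_k|\le M$ and $\partial_1w_k>0$.

The field
\[
Z=\hat f_k(\nabla w_k)\,e_1-\partial_1w_k\,D\hat f_k(\nabla w_k)
\]
is divergence free, and $Z_1\ge\hat f_k(\nabla w_k)\ge a|\partial_2w_k|$. Let $1/k\le t<1$. On the arc $\partial B_1\cap\{x_1>t\}$ we have
$w_k=M$, so $\nabla w_k$ is parallel to the outer normal $n$. On this arc convexity gives
\[
Z\cdot n=n_1\big[\hat f_k(\nabla w_k)-D\hat f_k(\nabla w_k)\cdot\nabla w_k\big]\le n_1\hat f_k(0).
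\]
The divergence theorem on $B_1\cap\{x_1>t\}$ now yields
\[
a\int_{B_1\cap\{x_1=t\}}|\partial_2w_k|\,\D x_2\le\int_{B_1\cap\{x_1=t\}}Z_1\,\D x_2\le2\hat f_k(0)\le a(M-1).
\]
Since $w_k=M$ at the ends of this chord, we get $w_k\ge1$ on $\{x_1\ge1/k\}$. By symmetry $w_k\le-1$ on $\{x_1\le-1/k\}$.

For $\tau\ge0$ we have $f_k(\tau e_1)\le f_k(0)+\tau f^\infty(e_1)$. Comparison with $M\Theta(kx_1)$ therefore shows that
$\int_{B_1}f_k(\nabla w_k)\dx$ is bounded. Hence a subsequence converges in $L^1(B_1)$ to some $u\in\bv(B_1)$ of finite energy, which
satisfies the asserted inequalities.

Finally let $z-u$ have compact support. We apply Lemma \ref{lem cal} with $v_k=w_k$, for which $\gamma_k(x,\nabla v_k)=0$, and with
$\eta=1$ near this support. It shows that $u$ is a local minimizer. \qed

\begin{cor}\label{cor split}
\begin{enumerate}
\item[i)] Let $f(\xi)=f_1(\xi_1)+f_2(\xi_2)$ be convex with \eqref{coerc}. Then all local minimizers are locally Lipschitz if and
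only if neither $f_1$ nor $f_2$ has an asymptote at $+\infty$ or at $-\infty$. Otherwise there is a bounded local minimizer with a jump.
\item[ii)] A convex density $f$ with \eqref{coerc} has no asymptote if and only if, for every convex $h:\rz^2\to[0,\infty)$, all local
minimizers for $f+h$ are locally Lipschitz.
\end{enumerate}
\end{cor}

\emph{Proof.} We have $d_f(\xi)=d_{f_1}(\xi_1)+d_{f_2}(\xi_2)$ in i) and $d_{f+h}\ge d_f$ in ii). So the regularity statements follow from
Lemma \ref{lem as} and Theorem \ref{thm reg}. Conversely, if for instance $f_1$ has an asymptote at $+\infty$, then
$g_{e_1}=f_2+{\rm const}$, which is not affine by \eqref{coerc}. In ii), if $f$ has an asymptote in direction $\nu$, we take
$h(\xi)=(\xi\cdot\nu^\perp)^2$ and obtain the profile $g_\nu(s)+s^2$. In both cases Theorem \ref{thm jump} applies. \qed

\begin{remark}
Let $f_1''$ be comparable to $(1+|t|)^{-\mu}$ and let $f_2$ be any convex function of superlinear growth. Then all local minimizers are
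locally Lipschitz exactly for $\mu\le2$. This is a statement about local regularity. The example of Theorem \ref{thm jump} does
not have Lipschitz boundary values.
\end{remark}

\subsection{The singular set for strictly convex densities}

It remains to consider densities all of whose asymptotes have affine profiles. The area integrand is of this type.
We do not have an explicit criterion for this class. The following theorem, which holds for all strictly convex densities,
reduces the question to the exclusion of jumps.

For a local minimizer $u$ let $\Sigma_u$ be the set of points of $\Omega$ having no neighbourhood in which $u$ is Lipschitz.

\begin{theorem}\label{thm seg}
Let $f$ be strictly convex with \eqref{coerc}, let $u$ be a local minimizer and $x_0\in\Sigma_u$. Then there are a direction $\nu$
in which $f$ has an asymptote and a segment $S\subset\Sigma_u$ of positive length which starts at $x_0$ and is orthogonal
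to $\nu$, with the following property. If $B'$ is the disc with diameter $S$ and $H=\{(x-x_0)\cdot\nu>0\}$, then $B'\Subset\Omega$ and
$u+\lambda\ind_H$ is a local minimizer in $B'$ for every $\lambda\ge0$.
\end{theorem}

\emph{Proof of Theorem \ref{thm seg}.} We use the notation of Lemma \ref{lem approx}. Again $N$ is the constant in \eqref{N}
for $\overline B_{R/4}(x_0)$.

\emph{Step 1. The direction $\nu$.} Suppose that $|\nabla w_k|\le L$ in a disc around $x_0$ along a subsequence. By strict convexity
of $f$ there is $c>0$ such that for large $k$
\[
f_k(\xi)+f_k(q)-2f_k\Big(\frac{\xi+q}2\Big)\ge c\qquad\mbox{if }|q|\le L,\ |\xi-q|=1 .
\]
For $x$ in this disc it follows that $\gamma_k(x,\xi)\ge c$ if $|\xi-\nabla w_k(x)|=1$. By convexity we get
$\gamma_k(x,\xi)\ge c(|\xi|-L-1)_+$ for all $\xi$. Then Lemma \ref{lem approx} shows that $u$ is Lipschitz near $x_0$, a contradiction.

Hence, for a subsequence, there are points $x_k\to x_0$ such that
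\[
p_k=\nabla w_k(x_k),\qquad|p_k|\to\infty,\qquad\nu_k=\frac{p_k}{|p_k|}\to\nu,\qquad s_k=\sigma_k(x_k)\to s .
\]
From $f_k^*(\sigma_k)\le N$ we obtain for all $\xi$
\begin{equation}\label{below}
f(\xi)\ge s\cdot\xi-N,\qquad f(\xi)\ge\sigma\cdot\xi-N\quad\mbox{a.e.~in }B_{R/4}(x_0).
\end{equation}
In particular $s\cdot\nu\le f^\infty(\nu)$. On the other hand $s_k\cdot\nu_k\ge(f_k(t\nu_k)-f_k(0))/t$ for $0<t\le|p_k|$. Letting first $k$ and then
$t$ tend to infinity we arrive at
\begin{equation}\label{extremal}
\sigma\cdot\nu\le f^\infty(\nu)=s\cdot\nu\qquad\mbox{a.e.~in }B_{R/4}(x_0).
\end{equation}
By \eqref{below} and \eqref{extremal}, $f$ has an asymptote in direction $\nu$.

\emph{Step 2. The segment $S$.} Define $V_k$ by $\nabla V_k=(\sigma_k-s_k)^\perp$ and $V_k(x_k)=0$, and let
$U_k=w_k-w_k(x_k)-p_k\cdot(x-x_k)$. Then
\[
\det(\nabla U_k,\nabla V_k)=(\nabla w_k-p_k)\cdot\big(Df_k(\nabla w_k)-Df_k(p_k)\big)
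\]
is positive wherever $\nabla U_k\ne0$. For large $k$ the closure of the rectangle
\[
Q_k=\Big\{x:\ |p_k\cdot(x-x_k)|<2M+1,\ |\nu_k^\perp\cdot(x-x_k)|<\frac R8\Big\}
\]
lies in $B_{R/4}(x_0)$, and $U_k$ has opposite signs on its two long sides. By Lemma \ref{para}, $V_k$ has a zero on one of the short sides.

By \eqref{N} the functions $V_k$ converge uniformly in $B_{R/4}(x_0)$ to a Lipschitz function $V$ with $\nabla V=(\sigma-s)^\perp$.
The width of $Q_k$ tends to zero. Hence $V$ vanishes at $x_0$ and at one of the points $x_0\pm\frac R8\nu^\perp$. Let $S$ be the
segment joining these two zeros. By \eqref{extremal} we have $\nu^\perp\cdot\nabla V=\nu\cdot(\sigma-s)\le0$ a.e., so $V$ is monotone along $S$.
Therefore
\begin{equation}\label{VS}
V=0\qquad\mbox{on }S .
\end{equation}

By strict convexity $f(\xi+\nu)-f(\xi)<f^\infty(\nu)$ for all $\xi$. If $u$ were Lipschitz near a point of $S$, then \eqref{subdiff} would
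give $\nu\cdot(\sigma-s)\le-c<0$ a.e.~near this point, contrary to \eqref{VS}. Thus $S\subset\Sigma_u$.

\emph{Step 3. Inserting a jump.} Let $\tilde u=u+\lambda\ind_H$, and let $z\in\bv_\loc(B')$ agree with $\tilde u$ outside of a compact subset
of $B'$. Choose $0\le\eta\in C_0^\infty(B')$ with $\eta=1$ near this set. By \eqref{VS} the function $V\ind_H$ is Lipschitz in $B'$, hence
\[
\int_H(\sigma-s)\cdot\nabla\eta\dx=\int_{B'}\det\big(\nabla\eta,\nabla(V\ind_H)\big)\dx=0 .
\]
Together with \eqref{extremal} this gives
\[
-\int(z-u)\,\sigma\cdot\nabla\eta\dx=-\lambda\int_Hs\cdot\nabla\eta\dx=\lambda f^\infty(\nu)\int_S\eta\,\D\mathcal H^1 .
\]
Now \eqref{cal} with $v_k=u_k$ and the subadditivity of $f^\infty$ imply
\[
\int\eta\,f(Dz)\ge\int\eta\,f(Du)+\lambda f^\infty(\nu)\int_S\eta\,\D\mathcal H^1\ge\int\eta\,f(D\tilde u).
\]
Hence $\tilde u$ has locally finite energy and is a local minimizer in $B'$. \qed

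\begin{cor}\label{cor equiv}
Let $f$ be strictly convex with \eqref{coerc}. The following statements about local minimizers on arbitrary planar domains are equivalent.
\begin{enumerate}
\item[i)] Every local minimizer is locally Lipschitz.
\item[ii)] Every bounded local minimizer is continuous.
\item[iii)] Every bounded local minimizer is of class $W^{1,1}_\loc$.
\end{enumerate}
\end{cor}

\emph{Proof.} We first check that a local minimizer $u$ is locally bounded. Subtracting an affine function we may assume
$f(\xi)>f(0)=0$ for $\xi\ne0$, and then \eqref{coerc} still holds. Take $B$, $M$ and $u_k$ from Lemma \ref{lem approx}. Let $\bar u_k$ and
$\bar u$ be obtained from $u_k$ and $u$ by truncation at the levels $\pm M$ inside $B$. Then $\bar u_k$ is locally Lipschitz, and
\[
f(\nabla u_k)=f(\nabla\bar u_k)+f\big(\nabla(u_k-\bar u_k)\big)\qquad\mbox{a.e.}
\]
From \eqref{lsc}, \eqref{jensen} and the minimality of $u$ we get $f(D(u-\bar u))=0$. Hence $u=\bar u$.

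Now suppose that i) fails. Then Theorem \ref{thm seg} provides two bounded local minimizers $u$ and $u+\ind_H$ in $B'$. They
cannot both be continuous, and they cannot both be of class $W^{1,1}_\loc$. The remaining implications are obvious. \qed

\begin{cor}\label{cor three}
Let $f\in C^2(\rz^2)$ be of linear growth with \eqref{coerc}, and let \eqref{mu} hold with $\mu=3$. Then every local minimizer is of class
$C^{1,\alpha}(\Omega)$ for all $\alpha<1$.
\end{cor}

\emph{Proof.} For such densities Beck and Schmidt \cite{BS} proved that every bounded solution of the relaxed Dirichlet problem, with
boundary datum in $W^{1,1}$, is of class $W^{1,1}$. A bounded local minimizer $u$ solves this problem, for its own trace, on every compactly contained
disc whose boundary is not charged by $|Du|$. Hence iii) of Corollary \ref{cor equiv} holds, and all local minimizers are locally
Lipschitz. We conclude as in Corollary \ref{cor reg}. \qed

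\begin{thebibliography}{99}

\bibitem{AFP} L.~Ambrosio, N.~Fusco, D.~Pallara, \emph{Functions of bounded variation and free discontinuity problems}.
Clarendon Press, Oxford, 2000.

\bibitem{BBM} L.~Beck, M.~Bul\'{\i}\v{c}ek, E.~Maringov\'a, Globally Lipschitz minimizers for variational problems with linear growth.
\emph{ESAIM Control Optim. Calc. Var.} 24 (2018), 1395--1413.

\bibitem{BGS} L.~Beck, F.~Gmeineder, M.~Sch\"affner, Non-uniformly elliptic variational problems on BV. arXiv:2601.23195.

\bibitem{BS} L.~Beck, T.~Schmidt, On the Dirichlet problem for variational integrals in BV.
\emph{J. Reine Angew. Math.} 674 (2013), 113--194.

\bibitem{Bi} M.~Bildhauer, \emph{Convex variational problems. Linear, nearly linear and anisotropic growth conditions}.
Lecture Notes in Mathematics 1818, Springer, Berlin, 2003.

\bibitem{BF1} M.~Bildhauer, M.~Fuchs, Splitting-type variational problems with linear growth conditions. arXiv:2004.08169.

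\bibitem{BF2} M.~Bildhauer, M.~Fuchs, Variational problems of splitting-type with mixed linear-superlinear growth conditions.
arXiv:2005.00790.

\bibitem{BF3} M.~Bildhauer, M.~Fuchs, On the exterior Dirichlet problem for variational integrals with linear growth: existence,
uniqueness and regularity of solutions from the class BV. arXiv:2612.04087.

\bibitem{BB} P.~Bousquet, L.~Brasco, Lipschitz regularity for orthotropic functionals with nonstandard growth conditions.
\emph{Rev. Mat. Iberoam.} 36 (2020), 1989--2032.

\bibitem{Ce} A.~Cellina, The classical problem of the calculus of variations in the autonomous case: relaxation and Lipschitzianity of
solutions. \emph{Trans. Amer. Math. Soc.} 356 (2004), 415--426.

\bibitem{DF} C.~De Filippis, Necessity of Ladyzhenskaya \& Ural'tseva's sufficient conditions in nonuniform ellipticity. arXiv:2608.30898.

\bibitem{EPT} M.~Eleuteri, S.~Perrotta, G.~Treu, Local Lipschitz continuity for energy integrals under unified general growth of fast and
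slow type. arXiv:2607.29425.

\bibitem{Fi} R.~Finn, New estimates for equations of minimal surface type. \emph{Arch. Rational Mech. Anal.} 14 (1963), 337--375.

\bibitem{FO} R.~Finn, R.~Osserman, On the Gauss curvature of non-parametric minimal surfaces. \emph{J. Analyse Math.} 12 (1964), 351--364.

\bibitem{Gi} M.~Giaquinta, Growth conditions and regularity, a counterexample. \emph{Manuscripta Math.} 59 (1987), 245--248.

\bibitem{GT} D.~Gilbarg, N.~S.~Trudinger, \emph{Elliptic partial differential equations of second order}. Second edition,
Springer, Berlin, 1983.

\bibitem{Gm} F.~Gmeineder, The sharp ellipticity threshold for $W^{1,1}$-regularity. arXiv:2609.29826.

\bibitem{HW} P.~Hartman, A.~Wintner, On the local behavior of solutions of non-parabolic partial differential equations.
\emph{Amer. J. Math.} 75 (1953), 449--476.

\bibitem{JS} H.~Jenkins, J.~Serrin, Variational problems of minimal surface type II. Boundary value problems for the minimal surface
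equation. \emph{Arch. Rational Mech. Anal.} 21 (1966), 321--342.

\bibitem{Ma} P.~Marcellini, Regularity and existence of solutions of elliptic equations with $p,q$-growth conditions.
\emph{J. Differential Equations} 90 (1991), 1--30.

\bibitem{Ra} T.~Rad\'o, \emph{On the problem of Plateau}. Springer, Berlin, 1933.

\bibitem{Sc} M.~Sch\"affner, Lipschitz bounds for nonuniformly elliptic integral functionals in the plane.
\emph{Proc. Amer. Math. Soc.} 152 (2024), 4717--4727.

\end{thebibliography}

\end{document}
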